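\documentclass[leqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\LL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\XX}{\mathbb X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fq}{\mathfrak q}
\newcommand{\one}{\mathbf 1}
\newcommand{\half}{\tfrac12}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\sumstar}{\sideset{}{^*}\sum}

\begin{document}

\title{Moments and non-vanishing of Dirichlet $L$-functions of fixed odd order}
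\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study, without any unproved hypothesis, the central values of the $L$-functions attached to primitive Dirichlet characters of a fixed odd order $r$ and conductor at most $X$. For composite $r$, we show that a proportion $(\log X)^{-o(1)}$ of these values are non-zero, and we obtain the conjectured power of $\log X$, up to an arbitrarily small loss, in the lower bound for the $2k$-th moment when $0\le k\le 1$. For prime $r$, the proportion of non-zero values is $\gg(\log X)^{-0.275}$.
\end{abstract}

\maketitle

\section{Introduction}

A conjecture going back to S. Chowla predicts that $L(1/2,\chi)\ne0$ for every primitive Dirichlet character $\chi$. The characters of a fixed order $r$ form a thin family in which to test it. For $r=2$, K. Soundararajan \cite{Sound} proved non-vanishing for a positive proportion of the characters. For $r=3$, S. Baier and M. P. Young \cite{BY} evaluated the first moment and deduced that $\gg X^{6/7-\eps}$ characters of conductor at most $X$ have a non-zero central value. P. Gao and L. Zhao \cite{GZ} assumed the generalized Riemann hypothesis (GRH) and determined the order of magnitude of all moments in the cubic and quartic families. Under the same assumption, they obtained a positive proportion of non-vanishing. Their lower bounds for the $2k$-th moment with $k<1/2$ depend on GRH because a twisted second moment is not available.

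More is known when the ground field contains the $r$-th roots of unity. Unconditional positive proportions were obtained by C. David, A. de Faveri, A. Dunn and J. Stucky \cite{DDDS} for cubic Hecke characters, by C. Castillo, A. de Faveri and A. Dunn \cite{CDD} for quartic ones, and by A. Diaconu, B. Ion, V. Pa\c sol and A. A. Popa \cite{DIPP} for all $r$, over fields containing the $2r$-th roots of unity. Over function fields, where the Riemann hypothesis is known, cubic families without roots of unity were treated by C. David, A. Florea and M. Lal\'in \cite{DFL} and by Z. Hong \cite{Hong}.

Over $\mathbb Q$, the average of $\chi(m)$ over characters of prime order $r$ is governed by a Hecke character whose conductor may have norm as large as $m^{r-1}$. Poisson summation over the family therefore loses its strength as $r$ grows. We have found no published unconditional non-vanishing result at the central point for a prime order $r\ge5$. In this paper, we treat all odd orders by a method that uses the factorization of the conductor instead.

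Let $\mathcal C_r(X)$ be the set of primitive Dirichlet characters of order $r$ and conductor at most $X$. It is well known that $|\mathcal C_r(X)|\asymp X(\log X)^{\tau(r)-2}$, where $\tau$ is the divisor function. Put $I(t)=t\log t-t+1$ and
\[
\delta_r=\begin{cases}0,& r\text{ composite},\\ I(2/\log3)+I(1/\log 3)=0.27432\ldots,& r\text{ prime}.\end{cases}
\]
Our main result counts the central values of a given size.

\begin{theorem}\label{thm:main}
Let $r\ge3$ be odd, $0\le k\le1$ and $\eps>0$. For large $X$,
\[
\#\left\{\chi\in\mathcal C_r(X):\ |L(\half,\chi)|\ge(\log X)^{k-\eps}\right\}\gg_{r,\eps}X(\log X)^{\tau(r)-2-k^2-\delta_r-\eps}.
\]
\end{theorem}

The family is expected to be unitary, so that its normalized $2k$-th moment should have order $(\log X)^{k^2}$. Theorem \ref{thm:main} gives the following lower bound, whose exponent for composite $r$ is the expected one apart from $\eps$.

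\begin{theorem}\label{thm:moments}
Let $r\ge3$ be odd, $0\le k\le1$ and $\eps>0$. For large $X$,
\[
\frac1{|\mathcal C_r(X)|}\sum_{\chi\in\mathcal C_r(X)}|L(\half,\chi)|^{2k}\gg_{r,\eps}(\log X)^{k^2-\delta_r-\eps}.
\]
\end{theorem}

The case $k=0$ of Theorem \ref{thm:main} bears on Chowla's conjecture.

\begin{theorem}\label{thm:nonvanishing}
Let $r\ge3$ be odd and let $X$ be large. The proportion of $\chi\in\mathcal C_r(X)$ with $L(1/2,\chi)\ne0$ is $\gg_{r,\eps}(\log X)^{-\eps}$ for every $\eps>0$ if $r$ is composite, and is $\gg_r(\log X)^{-0.275}$ if $r$ is prime.
\end{theorem}

This falls short of a positive proportion, and we do not consider even orders.

We now describe the proof. We average over products $\chi\overline{\chi'}$, where both factors have conductor about $\sqrt X$. The mean of such a product at a rational number $a/b$ is then essentially a square, and its sum over $ab\le X$ can be estimated by the large sieve for rationals of M. P. Young \cite{Young}. We need that inequality without its factor $X^\eps$, and we prove a suitable version in Section \ref{sec:sieve}. The use of difference sets is in the spirit of D. R. Heath-Brown \cite{HB}.

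For $ab$ of size $Xe^{-2H}$, the large sieve is efficient only if the conductors are first reduced by a factor near $e^H$. A typical integer does not have such a divisor for every $H$. We use H\"older's inequality to exchange one divisor of the conductor for a slightly smaller one. Enough exchanges exist once the conductor has more than $(\log\log X)/\log3$ prime factors, by the mechanism behind the theorem of H. Maier and G. Tenenbaum \cite{MT} on close divisors. This condition is typical for both factors when $r$ is composite. Imposing it when $r$ is prime accounts for $\delta_r$.

The resulting orthogonality relation stops just short of the length needed for a mollified second moment. We therefore cut the approximate functional equation into pieces, and mollify each piece only by the primes for which there is room. The blocks of primes and truncated exponentials in this step follow M. Radziwi{\l\l} and K. Soundararajan \cite{RS}, A. J. Harper \cite{Harper}, and W. Heap and K. Soundararajan \cite{HS}.

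\section{Preliminaries}

\subsection{Notation}
We fix an odd $r\ge3$ and take $\eps=1/K$, where the integer $K$ is large in terms of $r$. We set
\[
R=\sqrt X,\quad \LL=\log X,\quad n=\log\LL,\quad\lambda=\tau(r)-1,\quad \kappa=\frac1{400r^2},\quad\gamma=\frac\kappa{20},\quad\alpha=1+\gamma.
\]
Implied constants may depend on $r$ and $\eps$, except that those in $O(\eps)$ and $O(\eps n)$ depend on $r$ alone. The letter $m$ denotes a positive rational $a/b$ in lowest terms. We write $h(m)=ab$ and $\chi(m)=\chi(a)\overline\chi(b)$, and use the same convention for residue symbols.

\subsection{Characters of order dividing $r$}
For a prime $p\nmid r$, let $\cX_p$ be the set of non-principal characters modulo $p$ of order dividing $r$. Since $|\cX_p|=(r,p-1)-1$, the prime number theorem in progressions gives
\begin{equation}\label{eq:box}
\sum_{e^j<p\le e^{j+1}}\frac{|\cX_p|}p=\frac\lambda j\Big(1+O\Big(\frac1j\Big)\Big).
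\end{equation}

Let $d>1$ divide $r$, and let $\fa$ run over the integral ideals of $F_d=\mathbb Q(e^{2\pi i/d})$ coprime to $r$. We recall some facts on the power residue symbol. The characters of order $d$ modulo a prime $p\equiv1\pmod d$ are the symbols $(\cdot/\mathfrak p)_d$ with $\mathfrak p\mid p$, each occurring once. For a positive integer $a$, the map $\fa\mapsto(a/\fa)_d$ is a ray class character modulo $r^3a$, and $(a/\overline\fa)_d=\overline{(a/\fa)_d}$. This character is principal only if $a$ is a $d$-th power in $F_d$. As $d$ is odd and $F_d$ is abelian, this means that $a$ is a $d$-th power in $\mathbb Z$.

We quote two classical estimates. By a theorem of E. Landau \cite{Landau}, a non-principal ray class character $\xi$ of $F_d$ modulo a positive integer $f$ satisfies
\begin{equation}\label{eq:landau}
\sum_{N\fa\le x}\xi(\fa)\ll fx^{1-1/r}.
\end{equation}
Next, a non-principal character of odd order is not real, so it has no exceptional zero. The zero-free region and prime number theorem for Hecke characters \cite[Theorems 5.35 and 5.13]{IK} then show that, for some $c>0$,
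\begin{equation}\label{eq:pnt}
\sum_{p\le x}\ \sum_{\substack{\chi\bmod p\\ \text{of order }r}}\chi(m)\ll x\exp(-c\sqrt{\log x})
\end{equation}
whenever $m$ is not an $r$-th power and $h(m)\le\exp(\sqrt{\log x})$.

\begin{lemma}\label{lem:long}
If $M\ge1$ and $Y\ge M^{2r^2}$, then for any complex numbers $c_\fa$,
\[
\sum_{h(m)\le M}\Big|\sum_{N\fa\le Y}c_\fa\Big(\frac m\fa\Big)_d\Big|^2\ll YM^{2/5}\sum|c_\fa|^2.
\]
\end{lemma}

\begin{proof}
By duality, it suffices to show that for each $m$ with $h(m)\le M$,
\[
\sum_{h(m')\le M}\Big|\sum_{N\fa\le Y}\Big(\frac m\fa\Big)_d\overline{\Big(\frac{m'}\fa\Big)_d}\Big|\ll YM^{2/5}.
\]
By \eqref{eq:landau}, the terms where $m/m'$ is not a $d$-th power contribute $\ll M^2M^{2r-2}Y^{1-1/r}\le Y$. In the other terms, write $m'=a_1u^d/(b_1v^d)$ with $a_1,b_1$ free of $d$-th powers. Every prime factor of $a_1b_1$ divides $h(m)$, and its exponent is determined once we know which of $a_1,b_1$ it divides. Since $uv\le M^{1/3}$, there are $\ll M^{2/5}$ such $m'$.
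\end{proof}

\begin{lemma}\label{lem:large}
Suppose that $M\le X$ and $\exp(\LL^\eps/2)\le Y\le M^{4r^2}$. Let $T(m)=\sum_{Y<p\le eY}\sum_{\chi\in\cX_p}c_\chi\chi(m)$ with $|c_\chi|\le1$. Then $|T(m)|\le Y^{1-\kappa}$ for all but $O(M^{9/20})$ of the $m$ with $h(m)\le M$.
\end{lemma}

\begin{proof}
If $|T(m)|>Y^{1-\kappa}$, the characters of some order $d$ contribute at least $Y^{1-\kappa}/r$. Raise their sum to the least power $l$ with $Y^l\ge M^{2r^2}$, so that $Y^l\le M^{6r^2}$. The result is a sum over ideals of norm at most $(eY)^l$ with $\sum|c_\fa|^2\le l!(erY)^l$. By Lemma \ref{lem:long}, the number of such $m$ is $\ll l!\,O(1)^lM^{2/5}Y^{2\kappa l}$. Here $Y^{2\kappa l}\le M^{3/100}$, and $l!\,O(1)^l=M^{o(1)}$ because $l\ll\LL^{-\eps}\log M$.
\end{proof}

The next lemma provides cancellation among root numbers.

\begin{lemma}\label{lem:bilinear}
Let $Y_1\ge Y_2^{2r^2}$. Let $\chi$ run over the characters of order $r$ to prime moduli $p\le Y_1$, and $\chi'$ over the sets $\cX_{p'}$ with $p'\le Y_2$. For bounded coefficients,
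\[
\sum_\chi\sum_{\chi'}c_\chi c'_{\chi'}\,\chi(p')\chi'(p)\ll Y_1Y_2^{1/2}.
\]
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality, the square of the sum is
\[
\ll Y_1\sum_{\chi_1',\chi_2'}\Big|\sum_{N\fa\le Y_1}\Big(\frac{p_1'p_2'^{\,r-1}}\fa\Big)_r\chi_1'\overline{\chi_2'}(N\fa)\Big|.
\]
The terms with $p_1'=p_2'$ give $O(Y_1^2Y_2)$. If $p_1'\ne p_2'$, the inner character is not principal. Otherwise, comparing its values at $\fa$ and $\overline\fa$ would show that the residue symbol is real, hence principal. By \eqref{eq:landau}, these terms give $\ll Y_1Y_2^{r+2}Y_1^{1-1/r}\le Y_1^2$.
\end{proof}

\subsection{The approximate functional equation}
For a completely multiplicative function $\psi$ with $|\psi|\le1$, put
\[
\theta(A,\psi)=\frac1{\sqrt A}\sum_{a\ge1}\psi(a)e^{-\pi a^2/A^2},\qquad D(N,\psi)=\int_0^N\theta(A,\psi)\frac{\dif A}A=\sum_{a\ge1}\frac{\psi(a)}{\sqrt a}V\Big(\frac aN\Big),
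\]
where $V(t)=\int_t^\infty u^{-1/2}e^{-\pi u^2}\dif u$. Let $\psi$ be a primitive character of odd order and conductor $\fq>1$, with root number $\omega(\psi)$. Then $\psi$ is even and $\theta(A,\psi)=\omega(\psi)\overline{\theta(\fq/A,\psi)}$. Hence, for every $N>0$,
\begin{equation}\label{eq:afe}
V(0)L(\half,\psi)=D(N,\psi)+\omega(\psi)\overline{D(\fq/N,\psi)}.
\end{equation}
For such characters with coprime conductors $q_1,q_2$, we have
\begin{equation}\label{eq:root}
\omega(\psi_1\psi_2)=\omega(\psi_1)\omega(\psi_2)\psi_1(q_2)\psi_2(q_1).
\end{equation}

\subsection{Signed sums}
A \emph{signed sum} of a set of real numbers is a finite sum $\sum v(x)x$ over its elements, with $v(x)\in\{-1,0,1\}$. The following lemma adapts the idea of Maier and Tenenbaum \cite{MT}. See \cite{FGK} for this kind of model of prime factors.

\begin{lemma}\label{lem:poisson}
Let $\Pi$ be the Poisson process on $(0,\infty)$ with intensity $\mu\dif x/x$, where $\mu\log3>1$. For any real $t$ and any $U,\eta>0$, almost surely some signed sum of $\Pi\cap(U,\infty)$ lies within $\eta$ of $t$.
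\end{lemma}

\begin{proof}
Let $Y=Ue^l\ge|t|+\eta$, with $l$ a large integer, and let $N_i=|\Pi\cap(Ye^{-i},Y]|$. Form two signed sums of $\Pi\cap(U,Y]$, with independent uniformly distributed coefficients. Let $\varpi$ be the probability, given $\Pi$, that they differ by at most $\eta$.

Given all the $N_i$, the points are independent, and those in the cell $(Ye^{-i},Ye^{1-i}]$ have density $\ll e^i/Y$. We distinguish cases according to the first cell in which the coefficients differ, and obtain
\[
\E(\varpi\mid N_1,N_2,\dots)\ll\frac\eta Y\sum_{i\ge1}e^i3^{-N_{i-1}}+3^{-N_l}.
\]
The law of $(N_i)$ does not depend on $Y$, and $N_i/i\to\mu$. So the series converges almost surely, and $e^l3^{-N_l}\to0$ in probability. Also, the sum of the points below $Y$ has mean $\mu Y$. Thus there is $C=C(\mu)$ such that, for large $l$ and with probability at least $1/2$, we have $\varpi\le C\eta/Y$ and all the signed sums lie in $[-CY,CY]$.

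In this event, the Cauchy--Schwarz inequality shows that the signed sums meet at least $Y/(C\eta)$ of the intervals $[i\eta,(i+1)\eta)$. Their $\eta$-neighbourhood $\mathcal N$ therefore has measure at least $Y/C$. Independently, with probability $\gg_\mu1$, there are exactly two points $x,x'$ in $(Y,(C+4)Y]$. When they are ordered at random, $x-x'$ has density $\gg_\mu1/Y$ on $t-\mathcal N$. So $\Pi\cap(U,(C+4)Y]$ has a suitable signed sum with probability $\gg_\mu 1$. We replace $U$ by $(C+4)Y$ and repeat. The trials are independent, and the lemma follows.
\end{proof}

\section{A large sieve inequality for rationals}\label{sec:sieve}

With an additional factor $Q^\eps$, the following inequality is contained in the work of Young \cite{Young}. Our proof is different. It uses a version of the delta symbol of W. Duke, J. B. Friedlander and H. Iwaniec \cite{DFI} in which the weights are positive.

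\begin{proposition}\label{prop:sieve}
Let $B_1,B_2\ge1$, $Q\ge\sqrt{B_1B_2}$ and $0<\eta\le1$. Let $c_m$ be supported on the $m=a/b$ with $B_1\le a<2B_1$ and $B_2\le b<2B_2$. Then, with an absolute implied constant,
\[
\sum_{\substack{q\le Q\\q\text{ square-free}}}\Big(\frac qQ\Big)^\eta\ \sumstar_{\chi\bmod q}\Big|\sum_mc_m\chi(m)\Big|^2\ll\frac{Q^2}\eta\sum_m|c_m|^2,
\]
where the asterisk restricts the sum to primitive characters.
\end{proposition}

\subsection{A positive delta symbol}
Riemann's function $\xi(s)=\frac12s(s-1)\pi^{-s/2}\Gamma(s/2)\zeta(s)$ is the Mellin transform of a positive function which, with its derivatives, decays faster than any power at $0$ and $\infty$ (see \cite[\S10.1]{Tit}). Define $\rho$ by its Mellin transform
\[
\widetilde\rho(s)=\frac{\xi(s)\xi(3-s)\,\pi^{-(1+s)/2}\,\Gamma((3+s)/2)}{(s+\eta)(2+\eta-s)},\qquad-\eta<\Re s<2+\eta.
\]
Then $\rho$ is the multiplicative convolution of $(2+2\eta)^{-1}\min(t^\eta,t^{-2-\eta})$ with a fixed positive function. That function and its derivatives with respect to $\log t$ are $\ll\min(t^3,t^{-10})$. Hence, uniformly in $\eta$,
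\begin{equation}\label{eq:rho}
\rho(t)\asymp\min(t^\eta,t^{-2-\eta}),\qquad t\rho'(t)\ll\rho(t),\qquad t^2\rho''(t)\ll\rho(t).
\end{equation}

For $z=x+iy$ with $y>0$, let $v$ run over the numbers $|fz-g|/\sqrt y$, where $(f,g)$ runs over coprime pairs of integers up to sign. The completed Eisenstein series $E^*(z,s)=\pi^{-s/2}\Gamma(s/2)\zeta(s)\sum_vv^{-s}$ is invariant under $s\mapsto2-s$. Its only poles are at $0$ and $2$, and the latter is simple with residue $1$. Mellin inversion gives
\[
\sum_v\sum_{l\ge1}\frac{\rho(lv)}l=\frac1{2\pi i}\int_{(2+\eta/2)}\frac{s-1}2\cdot\frac{\xi(1+s)\xi(3-s)}{(s+\eta)(2+\eta-s)}E^*(z,s)\dif s.
\]
The integrand is odd under $s\mapsto2-s$, so its integral over $\Re s=1$ vanishes. The sum thus equals the residue at $s=2$, which is independent of $z$ and is $O(1/\eta)$.

Take $y=Q^{-2}$ and put $t(x)=(Q^{-2}+Q^2x^2)^{1/2}$. The pair with $f=0$ contributes a positive constant, and the other pairs have $v=ft(x-g/f)$. We multiply by $e(\Delta x)=e^{2\pi i\Delta x}$, integrate over $[0,1]$ and set $q=lf$. This shows that, for all integers $\Delta$,
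\begin{equation}\label{eq:delta}
C_0\one_{\Delta=0}=\sum_{q\ge1}J_q(\Delta)\int_{\mathbb R}\rho(qt(x))e(\Delta x)\dif x,\qquad J_q(\Delta)=\sum_{f\mid q}\frac fq\,\mathfrak c_f(\Delta).
\end{equation}
Here $0\le C_0\ll1/\eta$, and $\mathfrak c_f$ is Ramanujan's sum. The convergence is absolute, as the case $\Delta=0$ shows.

\subsection{Positivity}
For $m=a/b$ and $m'=a'/b'$, put $\Delta=ab'-a'b$. We regard functions of $\Delta$ as matrices indexed by $m,m'$, and write $\succeq$ for the positive semi-definite order.

The matrix $E_f=\one_{f\mid\Delta}$ detects equality in $\mathbb P^1(\mathbb Z/f\mathbb Z)$. For $l\ge2$, each point modulo $p^{l-1}$ has $p$ lifts modulo $p^l$. So $\mathfrak c_{p^l}=p^{l-1}(pE_{p^l}-E_{p^{l-1}})\succeq0$. On $\mathbb P^1(\mathbb F_p)$, the constant function and the functions $\chi(a)\overline\chi(b)$, with $\chi$ non-principal, are orthogonal. By Bessel's inequality,
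\[
J_p=pE_p-\Big(1-\frac1p\Big)E_1\succeq p\Big(E_p-\frac{E_1}{p+1}\Big)\succeq\sumstar_{\chi\bmod p}\chi(m)\overline{\chi(m')}.
\]
Now $J_q$ is multiplicative in $q$, and $J_{p^l}=p^{1-l}J_p+\sum_{i=2}^lp^{i-l}\mathfrak c_{p^i}$. The Schur product theorem gives
\begin{equation}\label{eq:psd}
J_q\succeq0\ \text{ for all }q,\qquad J_q\succeq\sumstar_{\chi\bmod q}\chi(m)\overline{\chi(m')}\ \text{ for square-free }q.
\end{equation}

\subsection{Proof of Proposition \ref{prop:sieve}}
By symmetry, assume that $B_1\le B_2$. Let $\sigma>0$ be a small absolute constant. After splitting the range of $b$ into $O(1)$ parts, we may suppose that $b=Be^u$ with $0\le u\le\sigma$ and $B\asymp B_2$. By \eqref{eq:psd}, the forms
\[
\mathcal H_{q,x}(c,c')=\sum_{m,m'}c_m\overline{c'_{m'}}J_q(\Delta)e\big(B^2x(m-m')\big)
\]
are positive semi-definite. Let $\Lambda$ be the maximum of $\sum_q\int\rho(qt(x))\mathcal H_{q,x}(c,c)\dif x$ over unit vectors $c$.

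Since $\Delta=B^2e^{u+u'}(m-m')$, the integral in \eqref{eq:delta} equals
\[
\int_{\mathbb R}\phi_{q,x}(u+u')e\big(B^2x(m-m')\big)\dif x,\qquad\phi_{q,x}(s)=e^{-s}\rho(qt(xe^{-s})).
\]
By \eqref{eq:rho}, the first two derivatives of $\phi=\phi_{q,x}$ are $\ll\phi(0)$ on $[0,1]$. Moreover,
\[
\phi(u+u')=\phi(0)+\int_0^\sigma\phi'(s)(\one_{u>s}+\one_{u'>s})\dif s+\int_0^\sigma\!\!\int_0^\sigma\phi''(s+s')\one_{u>s}\one_{u'>s'}\dif s\dif s'.
\]
Multiply \eqref{eq:delta} by $c_m\overline{c_{m'}}$ for a maximizing $c$, and sum over $m,m'$. The term $\phi(0)$ gives $\Lambda$. The other terms involve the forms $\mathcal H_{q,x}$ at truncations of $c$, and give $O(\sigma\Lambda)$ by the Cauchy--Schwarz inequality. Thus $C_0=\Lambda+O(\sigma\Lambda)$, and $\Lambda\ll1/\eta$.

We keep only $q\le Q$ and $x=w/Q^2$ with $0\le w\le1$, where $\rho(qt(x))\gg(q/Q)^\eta$. By \eqref{eq:psd}, every vector $c$ satisfies
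\[
\int_0^1\sum_{\substack{q\le Q\\q\text{ square-free}}}\Big(\frac qQ\Big)^\eta\ \sumstar_{\chi\bmod q}\Big|\sum_mc_m\chi(m)e\Big(\frac{wB^2m}{Q^2}\Big)\Big|^2\dif w\ll\frac{Q^2}\eta\sum_m|c_m|^2.
\]
As $B^2m/Q^2\ll1$, the same bound holds when the sum over $m$ is differentiated in $w$. The inequality $|F(0)|^2\le2\int_0^1(|F|^2+|F'|^2)$ completes the proof. \qed

\section{Mean values of characters of order $r$}

\subsection{Shapes of conductors}
We set
\[
\mu=\begin{cases}\lambda/2,&r\text{ composite},\\1/\log3+\eps,&r\text{ prime},\end{cases}\qquad\beta=\mu-1+\mu\log\frac\lambda\mu,\qquad\beta^-=\max(0,-\beta).
\]
In both cases $\mu\log3>1$ and $2\mu\log2>1$.

Let $\cJ_i=[\alpha^i,\alpha^{i+1})$ and let $i_0$ be a large constant. Let $i_1,i_2,i_3$ be the largest integers with
\[
\alpha^{i_1}\le\LL^\eps,\qquad\alpha^{i_2}\le\LL^{1-\eps},\qquad\alpha^{i_3}\le\gamma(1-10\gamma)\log R.
\]
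A \emph{shape} is a set $\cA$ of integers in $[\alpha^{i_0},\alpha^{i_3})$. The points $\alpha^{i_1}$ and $\alpha^{i_2}$ divide it into its bottom, middle and top parts.

We call $H$ \emph{reachable} in $\cA$ if there are finitely many functions $v_l:\cA\to\{-1,0,1\}$, vanishing on the bottom part, such that
\begin{equation}\label{eq:reach}
\sum_lv_l(j)\le0\ \text{ for all }j,\qquad H\le-\sum_jjv_l(j)\le(1+\kappa)H\ \text{ for all }l.
\end{equation}
For example, $H$ is reachable if a subset of the middle and top parts has its sum in $[H,(1+\kappa)H]$. A shape is \emph{admissible} if the following conditions hold.
\begin{itemize}
\item[(A1)] It has exactly one element in each $\cJ_i$ with $i_0\le i<i_1$ or $i_2\le i<i_3$.
\item[(A2)] For $\alpha^{i_1}\le x\le\alpha^{i_2}$, the number of its elements in $[\alpha^{i_1},x)$ is within $\eps n$ of $\mu\log(x/\alpha^{i_1})$.
\item[(A3)] Every $H$ with $\LL^\eps\le H\le(1-\kappa)\log R$ is reachable.
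\end{itemize}
By (A1), the sum of the top part lies between $(1-12\gamma)\log R$ and $(1-9\gamma)\log R$. By (A1) and (A2), the other elements have sum $o(\LL)$, and
\begin{equation}\label{eq:count}
|\cA\cap[1,x]|=\mu\log x+O(\eps n)\qquad(1\le x\le\LL).
\end{equation}

Let $\PP_0$ be the law of the random shape that contains each $j$ independently with probability $\mu/(j+\mu)$. Then $\PP_0(\cA)\asymp\LL^{-\mu}\prod_{j\in\cA}(\mu/j)$.

\begin{lemma}\label{lem:shapes}
The random shape is admissible with probability at least $\LL^{-O(\eps)}$.
\end{lemma}

\begin{proof}
Condition (A1) involves $O(\eps n)$ intervals. So it has probability $\LL^{-O(\eps)}$, and it is independent of the middle part.

We first show that (A1) makes every $H\in[\alpha^{i_2-2},(1-\kappa)\log R]$ reachable. Let $H\in\cJ_i$. If $i+2<i_3$, we use the element of $\cJ_{i+2}$, noting that $\alpha^3<1+\kappa$. Otherwise $H\gg\LL$, and we add the elements of the top part in increasing order until the sum reaches $H$. If the last element added lies in $\cJ_l$, then $(\alpha^l-\alpha^{i_2})/\gamma<H$. That element is therefore less than $\alpha(\gamma H+\alpha^{i_2})\le\kappa H$, as required.

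For $i_1\le i\le i_2-3$, let $\mathcal E_i$ be the event that the middle part carries functions $v_l$, with values in $\{-1,0,1\}$, such that
\[
\sum_lv_l\le0,\qquad\alpha<-\alpha^{-i}\sum_jjv_l(j)<1+\kappa\ \text{ for all }l.
\]
This event makes every $H\in\cJ_i$ reachable. It is increasing in $\cA$. It has probability $\gg1$, since an element of $\cJ_{i+2}$ suffices.

Consider the corresponding event for the process $\Pi$ of Lemma \ref{lem:poisson}. Choose a point $x>1$ so large that $\alpha<x/l_0<1+\kappa$ for some integer $l_0$. Let $w_0$ be the indicator of $x$, and let $w_{l_0}=0$. By Lemma \ref{lem:poisson}, applied with all rational parameters, there are almost surely coefficient vectors $w_1,\dots,w_{l_0-1}$, with disjoint supports in $(x,\infty)$, whose signed sums are as close as we wish to the numbers $x(1-l/l_0)$. Then the vectors $v_l=w_l-w_{l-1}$ have entries in $\{-1,0,1\}$, their sum is $-w_0$, and their signed sums lie in $(-1-\kappa,-\alpha)$.

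Given $\eta>0$, there is thus a constant $C$ such that these vectors exist in $\Pi\cap(1,C)$ with probability greater than $1-\eta$. Their existence is an open condition, and $\alpha^{-i}\cA\cap(1,C)$ tends in distribution to $\Pi\cap(1,C)$. Hence, for large $X$, we have $\PP_0(\mathcal E_i)\ge1-\eta$ whenever $i\ge i_1$ and $C\alpha^i\le\alpha^{i_2}$. This covers all but $O_\eta(1)$ values of $i$.

Increasing events in a product space are positively correlated \cite{Harris}. So all the $\mathcal E_i$ occur with probability $\gg_\eta(1-\eta)^{n/\log\alpha}$. This exceeds $\LL^{-\eps^3}$ when $\eta$ is small and $X$ is large. Finally, Chernoff's bound at $O(n)$ values of $x$ shows that (A2) fails with probability $\ll\LL^{-c\eps^2}$, where $c=c(r)>0$. Since $\eps$ is small, the lemma follows.
\end{proof}

\subsection{The family}
Let $\cF$ be the set of characters $\chi=\chi^-\chi^+$ of the following form. For an admissible shape $\cA$,
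\[
\chi^-=\prod_{j\in\cA}\chi_j,\qquad\chi_j\in\cX_{p_j},\qquad e^j<p_j\le e^{j+1},\qquad q^-=\prod_{j\in\cA}p_j.
\]
The character $\chi^+$ has order $r$ and prime modulus $p$, where $q=q^-p$ lies in $[R/2,R]$. Then
\begin{equation}\label{eq:sizes}
p_j\le eR^\gamma,\qquad R^{8\gamma}\le R/q^-\le R^{12\gamma},\qquad\sum_{\chi^-}\frac1{q^-}\le\prod_{p\le R}\Big(1+\frac rp\Big)\ll\LL^r.
\end{equation}
In particular, $\chi$ is primitive of conductor $q$, and $p$ is the largest prime factor of $q$.

Fix a non-zero smooth function $\Phi$, supported on $[1/2,1]$, with $0\le\Phi\le1$. We give $\chi$ the weight $\Phi_\chi=\Phi(q/R)$, and a pair $(\chi,\chi')$ the weight $\Phi_\chi\Phi_{\chi'}$. By \eqref{eq:box} and \eqref{eq:count}, the characters of shape $\cA$ have total weight
\begin{equation}\label{eq:shapeweight}
\asymp\frac R\LL\prod_{j\in\cA}\frac\lambda j=R\LL^{\beta+O(\eps)}\PP_0(\cA).
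\end{equation}
By Lemma \ref{lem:shapes}, the total weight of $\cF$ is $W=R\LL^{\beta+O(\eps)}$.

\begin{lemma}\label{lem:pairs}
There is a collection of pairs of admissible shapes with the following property. Let $\cP$ consist of all $(\chi,\chi')\in\cF^2$ with coprime conductors whose pair of shapes is in the collection. Then $\cP$ has weight at least $W^2/4$. The map $(\chi,\chi')\mapsto\chi\overline{\chi'}$ sends $\cP$ into $\mathcal C_r(X)$, and its fibres have at most $\LL^{2\mu\log2-1+O(\eps)}$ elements.
\end{lemma}

\begin{proof}
Let $\nu(\cA,\cA')$ count the pairs of subsets $\cB\subset\cA$, $\cB'\subset\cA'$ whose sums differ by at most $n^2$. We estimate the sum of $\nu(\cA,\cA')\PP_0(\cA)\PP_0(\cA')$ over admissible pairs.

Consider the $(\cB,\cB')$ for which the largest element $j$ of $\cB\cup\cB'$ lies in $(x,2x]$, and say $j\in\cB$. We have $\PP_0(\cA)=(\mu/j)\PP_0(\cA\setminus\{j\})$. Given $\cA\setminus\{j\}$ and $\cA'$, there are at most $x^{2\mu\log2}\LL^{O(\eps)}$ choices for $\cB\setminus\{j\}$ and $\cB'$, by \eqref{eq:count}. There are then $O(n^2)$ choices for $j$. These terms contribute $\ll x^{2\mu\log2-1}\LL^{O(\eps)}$, and summing over dyadic $x$ gives $\LL^{2\mu\log2-1+O(\eps)}$.

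By \eqref{eq:shapeweight} and Markov's inequality, the pairs of shapes with $\nu\le\LL^{2\mu\log2-1+O(\eps)}$ carry at least half the weight of $\cF^2$, for a suitable implied constant. They form our collection. For each pair of shapes, the conductors have a common factor on a proportion $\ll\sum_{j\ge\alpha^{i_0}}je^{-j}+o(1)$ of the weight. This is at most $1/2$ when $i_0$ is large.

For $(\chi,\chi')\in\cP$, the character $\chi\overline{\chi'}$ has order $r$ and conductor $qq'\le X$. Any other pair in the same fibre is determined by a factorization $qq'=q_1q_1'$. Each factor contains exactly one of the two largest primes, and up to symmetry $q_1$ contains that of $q$. Then $q_1=qf'/f$, where $f\mid q^-$, $f'\mid q'^-$ and $1/2\le f/f'\le2$. So the fibre has at most $2\nu$ elements.
\end{proof}

\subsection{Orthogonality}
For $\mathcal Q=\cP$ or $\mathcal Q=\cF^2$, and a positive integer $d$, put
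\[
S_d(m)=\sum_{\substack{(\chi,\chi')\in\mathcal Q\\(qq',d)=1}}\Phi_\chi\Phi_{\chi'}\,\chi(m)\overline{\chi'(m)}.
\]
We also write $X_0=X\exp(-2\LL^\eps)$.

\begin{proposition}\label{prop:orth}
For both choices of $\mathcal Q$, uniformly for $d\le X$,
\[
\sum_{\substack{h(m)\le X_0\\m\text{ not an $r$-th power}}}\frac{|S_d(m)|}{\sqrt{h(m)}}\ll X\exp(-\LL^{\eps/2}).
\]
\end{proposition}

\begin{proof}
We consider each dyadic range $M/2<h(m)\le M$, with $M\le X_0$.

\emph{Case 1: $M^{2r^2}\le R^{7\gamma}$.} Fix $\chi^-$ and $\chi'^-$, and put $Y=R/q^-$ and $Y'=R/q'^-$. If the sum over $\chi^+,\chi'^+$ is not empty, it equals $T(m)\overline{T'(m)}+O(Y)$. Here $T$ and $T'$ are the separate weighted sums over $\chi^+$ and $\chi'^+$, and the error accounts for equal moduli. The condition $p\nmid d$ removes only $O(1)$ terms from each sum.

If $M\le\exp(\LL^{1/3})$, then \eqref{eq:pnt} gives $T(m)\ll Y\exp(-c\sqrt\LL)$. For larger $M$, Lemma \ref{lem:long} gives $\sum_m|T(m)T'(m)|\ll YY'M^{2/5}$. In view of \eqref{eq:sizes}, the range contributes $\ll X\LL^{2r}\exp(-\LL^{1/3}/10)$ in either event.

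\emph{Case 2: $M^{2r^2}>R^{7\gamma}$.} Write $M=Xe^{-2H}$, so that $H\ge\LL^\eps$. Fix the shape $\cA$ of $\chi$ and the interval $(e^{j^+},e^{j^++1}]$ containing its largest prime. Put $\cA^+=\cA\cup\{j^+\}$. We may assume that $\sum_{j\in\cA^+}j\le\log R$ and $e^{j^+}\le R^{12\gamma}$. We do the same for $\chi'$. There are $\exp(O(n^2))$ choices in all.

By Mellin inversion, we may replace $\Phi_\chi\Phi_{\chi'}$ by $q^{it}q'^{it'}$, provided that our bounds are uniform in $t,t'$. The sum over $\chi$ then factors as $\prod_{j\in\cA^+}T_j(m)$, where $T_j$ is as in Lemma \ref{lem:large} with $Y=e^j$. Put
\[
s_j=1+e^{-j/2}|T_j(m)|,
\]
and define $T_j',s_j'$ in the same way. For $\mathcal Q=\cP$, the coprimality condition changes $T_j\overline{T_j'}$ by $O(e^j)$ at each common index $j$. So, for either $\mathcal Q$, the sum over pairs is
\[
\ll e^{O(n)}R\prod s_j\prod s_j'\ll e^{O(n)}R\Big(\prod s_j^2+\prod s_j'^{\,2}\Big).
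\]
By symmetry, we consider only $\prod s_j^2$.

Each $e^j$ is at most $R^{12\gamma}\le M^{4r^2}$. By Lemma \ref{lem:large}, apart from $O(nM^{9/20})$ values of $m$, we have
\begin{equation}\label{eq:pointwise}
s_j\le2e^{(1/2-\kappa)j}\qquad(j\in\cA^+,\ j\ge\alpha^{i_1}).
\end{equation}
As $s_j\ll e^{j/2}$ always, the exceptional $m$ contribute $\ll e^{O(n^2)}XM^{-1/20}$ in total. For the other $m$, we claim that
\begin{equation}\label{eq:claim}
\sum_m\prod_{j\in\cA^+}s_j^2\ll e^{O(n)}Me^{(1-\kappa/2)H}.
\end{equation}
Their total contribution is then $\ll e^{O(n^2)}R\sqrt Me^{(1-\kappa/2)H}=e^{O(n^2)}Xe^{-\kappa H/2}$, which suffices.

If $H>(1-\kappa)\log R$, then \eqref{eq:pointwise} gives $\prod s_j^2\le R^{1-2\kappa}\exp(O(\LL^\eps))$, and \eqref{eq:claim} follows.

Otherwise, $H$ is reachable. Take $v_1,\dots,v_{l_0}$ as in \eqref{eq:reach}, with $v_l(j^+)=0$, and put $\eta_j=-l_0^{-1}\sum_lv_l(j)$. Then $0\le\eta_j\le1$ and $\sum j\eta_j\le(1+\kappa)H$. We have the identity
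\[
\prod_js_j^2=\prod_js_j^{2\eta_j}\cdot\prod_{l=1}^{l_0}\Big(\prod_js_j^{2(1+v_l(j))}\Big)^{1/l_0}.
\]
By \eqref{eq:pointwise}, the first product on the right is at most $e^{O(n)}e^{(1-2\kappa)(1+\kappa)H}\le e^{O(n)}e^{(1-\kappa)H}$. By H\"older's inequality, it remains to prove that, for each $l$,
\begin{equation}\label{eq:piece}
\sum_{h(m)\le M}\prod_js_j^{2(1+v_l(j))}\ll e^{O(n)}M.
\end{equation}

Let $T_j^{(2)}$ be the part of $T_j^2$ that comes from pairs of distinct primes. Then
\[
s_j^2\ll1+e^{-j}|T_j|^2,\qquad s_j^4\ll1+e^{-2j}|T_j^{(2)}|^2.
\]
After expanding, the product in \eqref{eq:piece} is bounded by $e^{O(n)}$ terms of the form $|\sum c_\chi\chi(m)|^2$, with $\sum|c_\chi|^2\le e^{O(n)}$. The characters in them are primitive, with square-free conductors at most
\[
\exp\Big(\sum_j(1+v_l(j))(j+1)\Big)\le e^{O(n)}Re^{-H}=e^{O(n)}\sqrt M.
\]
We apply the dual form of Proposition \ref{prop:sieve}, with $Q=e^{O(n)}\sqrt M$ and $\eta=1/\LL$, on $O(\LL^2)$ dyadic boxes. This gives \eqref{eq:piece}.
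\end{proof}

\subsection{The longest sums}
From now on, $\psi=\chi\overline{\chi'}$ is the random character obtained by choosing $(\chi,\chi')\in\cP$ with probability proportional to its weight. Its conductor is $\fq=qq'\in[X/4,X]$. We use $\PP$ and $\E$ for probability and expectation.

\begin{proposition}\label{prop:theta}
For $0<A\le R$, we have $\E|\theta(A,\psi)|^2\ll\LL^{\beta^-+O(\eps)}$.
\end{proposition}

\begin{proof}
By positivity, we extend the sum to $\mathcal Q=\cF^2$. Then $S_d(m)=|\sum_{(q,d)=1}\Phi_\chi\chi(m)|^2$, and
\[
W^2\,\E|\theta(A,\psi)|^2\ll\sum_{m=a/b}\ \sum_{d\ge1}\frac1Ae^{-\pi d^2(a^2+b^2)/A^2}S_d(m).
\]
The terms with $d\max(a,b)>R\LL$ are negligible. For $U>0$,
\begin{equation}\label{eq:dsum}
\sum_{d\ge1}A^{-1}e^{-\pi d^2U^2/A^2}\ll U^{-1}e^{-U^2/R^2}.
\end{equation}
Since $r\ge3$, the $r$-th powers $m$ therefore contribute $O(W^2)$. The coefficient of $S_d(m)$ is $\ll1/(d\sqrt{ab})$. So the other $m$ with $h(m)\le X_0$ contribute $O(W^2)$, by Proposition \ref{prop:orth}.

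The remaining $m$ lie in $O(\LL^{2\eps})$ boxes $[B_1,2B_1)\times[B_2,2B_2)$, with $U=\max(B_1,B_2)\ge\frac12R\exp(-\LL^\eps)$. We use the dual form of Proposition \ref{prop:sieve} with $Q=U$ and $\eta=1$. If $U>R$, it shows that the sum of $S_d(m)$ over the box is $\ll U^3W/R$.

Suppose that $U\le R$. By (A1), each prime in the bottom part of a conductor $q$ is at most a constant times the product of the smaller ones. By induction, consecutive divisors of the product of these primes have bounded ratio. That product exceeds $2\exp(\LL^\eps)$, so it has a divisor $f$ with $R/U\le f\ll R/U$. We choose one for each $\chi$, and group the $\chi$ according to their component modulo $f$. The number of groups is
\[
\ll\frac RU\prod_{p\le\exp(\LL^\eps+1)}\Big(1+\frac rp\Big)\ll\frac RU\LL^{O(\eps)}.
\]
In each group, the complementary components have conductors $q/f$ with $U\ll q/f\le U$. The Cauchy--Schwarz inequality and the large sieve now bound the sum of $S_d(m)$ over the box by $\LL^{O(\eps)}RUW$.

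By \eqref{eq:dsum}, all the boxes together contribute $\ll\LL^{O(\eps)}RW=\LL^{-\beta+O(\eps)}W^2$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\subsection{Reduction to two moments}
Put $z_0=1$, and for $1\le j\le K-1$ put
\[
z_j=\exp(\LL^{j\eps}),\qquad P_j=\sum_{z_{j-1}<p\le z_j}\ \sum_{1\le l\le n^2}\frac{\psi(p)^l}{lp^{l/2}},\qquad G_j=P_1+\dots+P_j.
\]
Write $G=G_{K-1}$. Let $\cG$ be the event that $|P_j|\le n^7$ for all $j$. Let $\cT\subset\cG$ be the event that, in addition, $|\Re P_j-k\eps n|\le n^{3/4}$ for all $j$.

\begin{proposition}\label{prop:upper}
We have $\PP(\cT)\ll\LL^{-k^2+O(\eps)}$ and $\E\big(|L(\half,\psi)|^2\one_\cT\big)\ll\LL^{2k-k^2+\beta^-+O(\eps)}$.
\end{proposition}

\begin{proposition}\label{prop:lower}
We have $\E\big(|L(\half,\psi)|\one_\cT\big)\gg\LL^{k-k^2-O(\eps)}$.
\end{proposition}

These two propositions imply the theorem. Let $C=C(r)$ be large. By the bound for $\PP(\cT)$, the $\psi$ with $|L(\half,\psi)|<\LL^{k-C\eps}$ are negligible in Proposition \ref{prop:lower}. The Cauchy--Schwarz inequality then gives
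\[
\PP\big(|L(\half,\psi)|\ge\LL^{k-C\eps}\big)\gg\LL^{-k^2-\beta^--O(\eps)}.
\]
Every weight is at most $1$. So, by Lemma \ref{lem:pairs}, the number of distinct characters in this event is
\[
\gg X\LL^{2\beta-2\mu\log2+1-\beta^--k^2-O(\eps)}.
\]
Now $2\beta-2\mu\log2+1=2\mu-1+2\mu\log(\lambda/2\mu)$. For composite $r$, this equals $\lambda-1=\tau(r)-2$, and $\beta^-=0$. For prime $r$, it equals $-I(2\mu)$, and $\beta^-=I(\mu)$. As $\eps$ is arbitrarily small, Theorem \ref{thm:main} follows.

\subsection{The random model}
Given $\fq$, let $\XX$ be the completely multiplicative function with $\XX(p)=0$ for $p\mid\fq$, and with the other $\XX(p)$ independent and uniform on the $r$-th roots of unity. If $a/b$ is an $r$-th power, then $\psi(a)\overline\psi(b)$ and $\XX(a)\overline\XX(b)$ both equal $\one_{(ab,\fq)=1}$. Otherwise, the latter has mean zero. Consider a sum over all pairs $a,b$, coprime or not, of the form
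\[
F(\psi)=\sum_{ab\le X_0}\frac{c(a,b)\psi(a)\overline\psi(b)}{\sqrt{ab}},\qquad|c(a,b)|\le\exp(n^{O(1)}).
\]
Proposition \ref{prop:orth}, with $d=(a,b)$, shows that
\begin{equation}\label{eq:transfer}
\E F(\psi)=\E F(\XX)+O\big(\exp(-\LL^{\eps/3})\big).
\end{equation}

We apply this to polynomials in the $P_j,\overline{P_j}$ of degree $n^{O(1)}$, with coefficients at most $\exp(n^{O(1)})$. They may be multiplied by a sum $\sum c_a\psi(a)/\sqrt a$ with $c_a\ll1$, and by the conjugate of such a sum. The bound on $c(a,b)$ holds because an integer up to $X$ has $O(\LL)$ prime power divisors. A polynomial of this kind in $P_1,\dots,P_j$ and their conjugates has length at most $\exp(n^{O(1)}\LL^{j\eps})=X^{o(1)}$.

We write $\E^*$ and $\|\cdot\|_l$ for expectations and norms with $\psi$ replaced by $\XX$. Our estimates for them hold conditionally on $\fq$, and uniformly in $\fq$ because $\sum_{p\mid\fq}1/p\ll1$.

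The terms $Y_p$ of $P_j(\XX)$ that come from different primes are independent. For $p\nmid\fq$, they satisfy
\[
Y_p\ll p^{-1/2},\qquad\E^*Y_p\ll p^{-3/2},\qquad\E^*Y_p^2\ll p^{-3/2},\qquad\E^*|Y_p|^2=p^{-1}+O(p^{-3/2}).
\]
By Mertens' formula and Hoeffding's inequality,
\begin{equation}\label{eq:model}
\E^*e^{2t\Re P_j}\asymp e^{t^2\eps n}\quad(-1\le t\le1),\qquad\|P_j\|_l\ll\sqrt{ln}\quad(l\ge1).
\end{equation}
Expanding the fourth power also gives $\|\sum_{a\le X}c_a\XX(a)/\sqrt a\|_4\ll\LL$ when $c_a\ll1$.

Let $\ell=\lceil n^{10}\rceil$ and $E_\ell(z)=\sum_{l\le\ell}z^l/l!$.

\begin{lemma}\label{lem:taylor}
Let $Z$ be a linear form in the $P_j,\overline{P_j}$ with coefficients bounded by $n$. On $\cG$, we have $E_\ell(Z)=e^Z+O(e^{-\ell})$ and $|E_\ell(Z)|\asymp|e^Z|$. Moreover,
\[
\|E_\ell(Z)-e^Z\|_4\ll e^{-\ell},\qquad\E\big(|E_\ell(Z)|^2\one_{\cG^c}\big)\ll e^{-\ell}.
\]
\end{lemma}

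\begin{proof}
On $\cG$ we have $Z\ll n^8$, which gives the first two assertions. By \eqref{eq:model}, the norm is at most $\sum_{l>\ell}O(n^{3/2}\sqrt l)^l/l!\ll e^{-\ell}$. Outside $\cG$, we have $|E_\ell(Z)|\le e^{O(n^8)}\max_j(|P_j|/n^7)^\ell$. By \eqref{eq:transfer} and \eqref{eq:model}, the mean square of this bound is $\ll e^{O(n^8)}O(\ell n^{-13})^\ell\ll e^{-\ell}$.
\end{proof}

We apply the lemma with $Z=tG$, where $-1\le t\le1$. Together with \eqref{eq:transfer} and \eqref{eq:model}, it gives
\begin{equation}\label{eq:expmoment}
\E\big(e^{2t\Re G}\one_\cG\big)\ll\E|E_\ell(tG)|^2\ll\LL^{t^2}.
\end{equation}

\subsection{Proof of Proposition \ref{prop:upper}}
The bound for $\PP(\cT)$ follows from \eqref{eq:expmoment} with $t=k$.

Fix a smooth increasing function $g$, with $g(x)=0$ for $x\le1$ and $g(x)=1$ for $x\ge2$. Let $H_j=\LL^{(j+1)\eps}$. For $1\le j\le K-2$, put
\[
g_j(x)=g(x/H_j)-g(x/H_{j+1}),\qquad D_j=\int_0^Rg_j\Big(\log\frac RA\Big)\theta(A,\psi)\frac{\dif A}A.
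\]
We have $H_{K-1}=\LL$, and $\theta(A,\psi)$ is negligible for $A\le Re^{-\LL}=1/R$. So \eqref{eq:afe} with $N=R$ gives
\[
L(\half,\psi)\ll1+\sum_{j=1}^{K-2}|D_j|+\int_{Re^{-2H_1}}^R|\theta(A,\psi)|\frac{\dif A}A.
\]
By Proposition \ref{prop:theta}, the integral has mean square $\ll\LL^{\beta^-+O(\eps)}$.

Fix $j$ and put $y=\log z_j=\LL^{j\eps}$. On $\cT$, we have $|e^{(k-1)G_j}|^2=y^{2k(k-1)}\LL^{o(1)}$. Hence
\[
\E\big(|D_j|^2\one_\cT\big)\ll y^{2k-2k^2}\LL^\eps\,\E\big|D_jE_\ell((k-1)G_j)\big|^2.
\]
Up to a negligible error, $D_j$ is a sum $\sum c_a\psi(a)/\sqrt a$ with $c_a\ll1$ and $a\le\LL Re^{-H_j}$. The truncated exponential has length $\exp(n^{O(1)}y)$, and $H_j=y\LL^\eps$. So \eqref{eq:transfer} applies. By Lemma \ref{lem:taylor}, it is now enough to prove that
\begin{equation}\label{eq:modelsecond}
\E^*\big|D_je^{(k-1)G_j}\big|^2\ll y^{k^2}\LL^{O(\eps)},
\end{equation}
because $y^{2k-k^2}\le\LL^{2k-k^2}$.

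By Mellin inversion,
\[
D_j(\XX)=\frac1{4\pi i}\int_{(1)}\pi^{-1/4-s/2}\,\Gamma\Big(\frac14+\frac s2\Big)L(\half+s,\XX)R^s\widehat g_j(s)\dif s,
\]
where $\widehat g_j(s)=\int g_j(x)e^{-sx}\dif x\ll H_{j+1}(1+H_j|s|)^{-4}$ for $\Re s\ge0$. Thus the left side of \eqref{eq:modelsecond} is a double integral of
\[
\mathcal Z(s,s')=\E^*\Big(L(\half+s,\XX)L(\half+s',\overline\XX)\,e^{2(k-1)\Re G_j}\Big).
\]
This is an Euler product. For $p\nmid\fq$, its factors are
\[
1+\frac{(p^{-s}+(k-1)\one_{p\le z_j})(p^{-s'}+(k-1)\one_{p\le z_j})}p+O(p^{-3/2}),
\]
so it converges for $\Re s,\Re s'>0$. We move to the lines $s=1/\LL+it$ and $s'=1/\LL+it'$.

The inequality $1-\cos(t\log p)\le\min(2,|t|\log p)$ gives
\[
\Re\sum_{p\le z_j}p^{-1-s}\ge\log y-2\log(1+y|t|)-O(1).
\]
Since $-1\le k-1\le0$, it follows that
\[
\mathcal Z(s,s')\ll|\zeta(1+s+s')|\,y^{k^2-1}(1+y|t|)^2(1+y|t'|)^2.
\]
The double integral is therefore
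\[
\ll H_{j+1}^2y^{k^2-1}\iint\Big(1+\frac1{\LL^{-1}+|t+t'|}\Big)\frac{\dif t\dif t'}{(1+y|t|)^2(1+y|t'|)^2}\ll nH_{j+1}^2y^{k^2-2}.
\]
As $H_{j+1}=y\LL^{2\eps}$, this proves \eqref{eq:modelsecond}. \qed

\subsection{Proof of Proposition \ref{prop:lower}}
Define
\[
u(x)=\Big(\frac{\sin(xn^{-2/3})}{xn^{-2/3}}\Big)^{2\lceil n\rceil},\qquad\cM=e^{-G}\prod_{j=1}^{K-1}u(\Re P_j-k\eps n).
\]
We have $0\le u\le1$. Also $u(x)\le n^{-n/6}$ for $|x|>n^{3/4}$, and $u(x)\ge\exp(-O(n^{2/3}))$ for $x\ll\sqrt n$.

The function $u$ is the Fourier transform of a probability measure on $[-n,n]$. Hence $\cM$ is an average of terms $ce^Z$, where $|c|=1$ and $Z$ is as in Lemma \ref{lem:taylor}. Let $\cM^\flat$ be the same average with $e^Z$ replaced by $E_\ell(Z)$. We shall show that
\begin{equation}\label{eq:first}
\big|\E\big(L(\half,\psi)\cM^\flat\big)\big|\gg\LL^{-k^2-\eps}.
\end{equation}

First, we deduce the proposition from this. By \eqref{eq:afe} and Proposition \ref{prop:theta}, we have $\E|L(\half,\psi)|^2\ll\LL^{O(1)}$. By Lemma \ref{lem:taylor} and the Cauchy--Schwarz inequality, we may therefore replace $\cM^\flat$ by $\cM\one_\cG$ in \eqref{eq:first}. By \eqref{eq:expmoment},
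\[
\E\big(|\cM|^2\one_{\cG\setminus\cT}\big)\ll\LL n^{-n/3},
\]
which is smaller than any fixed power of $1/\LL$. So we may further replace $\cG$ by $\cT$. On $\cT$ we have $|\cM|\le\LL^{-k+O(\eps)}$, and the proposition follows.

To prove \eqref{eq:first}, we use \eqref{eq:afe} with $N=X^{1-\gamma/(40r^2)}$.

\emph{The term with the root number.} We expand $\cM^\flat$ into monomials. The absolute values of its coefficients have sum $X^{o(1)}$. We write $\overline{D(\fq/N,\psi)}$ as an absolutely convergent Mellin integral on $\Re s=1$. The term is then
\[
\ll\frac{X^{1+o(1)}}{NW^2}\ \sup_{a,b,\ \Re s=1}\Big|\sum_{(\chi,\chi')\in\cP}\Phi_\chi\Phi_{\chi'}(\fq/X)^s\,\omega(\psi)\psi(a)\overline\psi(b)\Big|.
\]

Choose $i$, with $i_2\le i<i_3$, such that all primes $p_j$ with $j\in\cJ_i$ lie between $R^{\gamma/(8r^2)}$ and $R^{\gamma/(2r^2)}$. By (A1), the shape of $\chi'$ has exactly one element $j$ in $\cJ_i$. We fix $j$, the character $\chi^-$, and all components of $\chi'$ other than $\chi_j'$. This fixes both shapes.

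By \eqref{eq:root}, the only factor that involves both remaining variables is $\chi^+(p_j')\overline{\chi_j'}(p)$. The weights and the coprimality conditions separate. Lemma \ref{lem:bilinear} thus bounds the inner sum by $O(e^{j/2}R/q^-)$. The other components of $\chi'$ can be chosen in $\ll Re^{-j}\LL^r$ ways. By \eqref{eq:sizes}, the supremum is $\ll X^{1-\gamma/(32r^2)}\LL^{O(1)}$. So this term is bounded by a negative power of $X$.

\emph{The main term.} The sum $D(N,\psi)$ may be truncated at $N\LL$. By \eqref{eq:transfer} and Lemma \ref{lem:taylor},
\[
\E\big(D(N,\psi)\cM^\flat\big)=\E^*\big(D(N,\XX)\cM\big)+O(\LL^{-10}).
\]
The variable $\cM$ depends only on the primes up to $z=z_{K-1}$, and $\|\cM\|_2\ll\LL$. Averaging over the larger primes replaces $D(N,\XX)$ by
\[
\sum_b\frac1{b^{r/2}}\sum_a\frac{\XX(a)}{\sqrt a}V\Big(\frac{ab^r}N\Big).
\]
Here $a$ is composed of primes up to $z$, and $b$ of larger primes not dividing $\fq$.

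The terms with $b>1$ have $L^2$-norm $\ll\LL z^{-1/2}$. For $b=1$, we use $V(a/N)-V(0)\ll(a/N)^{1/\log z}$. Replacing $V(a/N)$ by $V(0)$ therefore causes an error with $L^2$-norm
\[
\ll N^{-1/\log z}\prod_{p\le z}\Big(1+O\Big(\frac1p\Big)\Big)\ll\exp(-\LL^\eps/2).
\]
Finally, $\sum_a\XX(a)/\sqrt a=e^G(1+O(2^{-n^2/2}))$. We conclude that
\[
\E\big(L(\half,\psi)\cM^\flat\big)=\E^*\prod_{j=1}^{K-1}u(\Re P_j-k\eps n)+O(\LL^{-10}).
\]

Given $\fq$, the factors are independent. Consider the probability measure with density proportional to $e^{2k\Re P_j}$. Under it, the $Y_p$ remain independent, and $\Re Y_p$ has mean $k/p+O(p^{-3/2})$ for $p\nmid\fq$. So $\Re P_j$ has mean $k\eps n+O(1)$ and variance $O(n)$. By Chebyshev's inequality and \eqref{eq:model}, the conditional expectation of the $j$-th factor is at least $\exp(-k^2\eps n-O(n^{2/3}))$. Taking the product over $j$ proves \eqref{eq:first}. \qed

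\section{Proof of Theorems \ref{thm:moments} and \ref{thm:nonvanishing}}

Each character counted in Theorem \ref{thm:main} contributes at least $(\log X)^{2k^2-2\eps}$ to the $2k$-th moment. Dividing by $|\mathcal C_r(X)|$ and renaming $\eps$ gives Theorem \ref{thm:moments}. For Theorem \ref{thm:nonvanishing}, we take $k=0$ in Theorem \ref{thm:main}, and recall that $\delta_r=0$ for composite $r$ and $\delta_r<0.275$ for prime $r$. \qed

\end{document}
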